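\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\E}{\mathfrak{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Boot}{\mathcal{B}}
\newcommand{\Der}{\mathcal{D}}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\KK}{KK}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\colim}{colim}
\newcommand{\KU}{\mathrm{KU}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Purely infinite $C^*$-algebras with finitely many ideals]{Classification of purely infinite $C^*$-algebras with finitely many ideals: triangular matrices and decidability}
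\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ideal-related $\K$-theory classifies the separable, nuclear, purely infinite $C^*$-algebras in the bootstrap class over a finite primitive ideal space $X$ only for very special $X$. We prove two classification theorems that hold for every $X$.

First, let $h$ be the height of $X$. Once the primes $p\le h/2+1$ are inverted, these algebras are classified up to stable isomorphism by $X$-triangular matrices of square zero, and an isomorphism of ideal-related $\K$-theory lifts exactly when it comes from a triangular chain map. The set of primes is optimal for every $h$: for each prime $p$ we construct a counterexample of height $2p-2$.

Second, with no primes inverted, isomorphism and the lifting problem are decidable for presented algebras whose simple subquotients have explicitly given, finitely generated $\K$-theory. In particular, isomorphism is decidable for higher-rank Cuntz-Krieger algebras with finitely many ideals.
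\end{abstract}

\maketitle

\section{Introduction}

By the theorem of E.~Kirchberg and N.C.~Phillips, two abelian groups determine a stable Kirchberg algebra in the UCT class, \cite{Kir00,Phi00}. For nonsimple algebras with primitive ideal space $X$, Kirchberg reduced isomorphism to $\KK(X)$-equivalence. One then has to tell when two algebras are $\KK(X)$-equivalent. R.~Meyer and R.~Nest asked whether some tractable invariant does this for all finite $X$, \cite[\S6]{MN09}.

Ideal-related $\K$-theory does not. It fails already over spaces with four points, \cite{MN12,BK11}, and S.~Arklint, G.~Restorff and E.~Ruiz showed that even for a Cuntz-Krieger algebra its automorphisms need not lift, \cite{ARR16}. The known positive results restrict either the space or the algebras severely.

A Cuntz-Krieger algebra, however, comes with more than its $\K$-groups. It comes with a block triangular integer matrix from which they are computed. In this article we determine exactly how far classification by such matrices extends to arbitrary purely infinite algebras with finitely many ideals. A prime $p$ causes no trouble as long as all chains of primitive ideals have at most $2p-2$ members, and it can do so as soon as there are chains with $2p-1$ members. We then show that for finitely generated $\K$-theory the isomorphism problem has an algorithmic solution over every finite space, with no condition on primes.

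Notation is fixed in \S\ref{sec:pre}. The results are stated in \S\ref{sec:overview}, together with an account of earlier work.

\section{Prerequisites}\label{sec:pre}

Throughout, $X$ is a finite $T_0$-space, $N$ is a positive integer, and $\Lambda=\Z[1/N]$. All $C^*$-algebras are separable.

\subsection{$C^*$-algebras over $X$}
Let $U_x$ be the smallest open set containing $x$, and write $x\le y$ if $U_x\subseteq U_y$. The \emph{height} of $X$ is the largest $h$ for which there is a chain $x_0<\dots<x_h$.

A $C^*$-algebra over $X$ is a $C^*$-algebra $\A$ with a continuous map $\operatorname{Prim}\A\to X$. Each locally closed $Y\subseteq X$ gives a subquotient $\A(Y)$. We call $\A$ a \emph{Kirchberg $X$-algebra} if this map is a homeomorphism and $\A$ is nuclear and $\mathcal O_\infty$-absorbing. The \emph{ideal-related $\K$-theory} $\K_X(\A)$ consists of the groups $\K_*(\A(Y))$ and the maps in the six-term sequences of all pairs $U\subseteq Y$ with $U$ open in $Y$.

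Let $\C_x$ be the algebra $\C$ placed at $x$. Then $\KK_*(X;\C_x,\A)=\K_*(\A(U_x))$. The \emph{bootstrap class} $\Boot(X)$ is the localizing subcategory of $\KK(X)$ generated by the $\C_x$. A nuclear $\A$ lies in $\Boot(X)$ if and only if every $\A(x)$ satisfies the UCT. A morphism in $\Boot(X)$ is invertible if and only if it is a \emph{$\K$-equivalence}, that is, bijective on all $\K_*(\A(x))$. See \cite{MN09} for these facts.

We write $\Boot(X;\Lambda)$ for the full subcategory of objects whose groups $\K_*(\A(x))$ are $\Lambda$-modules. It contains $\A\otimes M_{N^\infty}$ for every $\A\in\Boot(X)$.

\begin{theorem}[{\cite{Kir00,Gab24}, \cite[\S5]{MN09}}]\label{thm:kirchberg}
Every object of $\Boot(X)$ is isomorphic to a stable Kirchberg $X$-algebra. A $\KK(X)$-equivalence between Kirchberg $X$-algebras is induced by an $X$-equivariant isomorphism if both algebras are stable, or if both are unital and it preserves the class of the unit.
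\end{theorem}

\subsection{Triangular complexes}
Let $\Z X$ be the incidence ring, whose modules are the functors from $(X,\le)$ to abelian groups. Let $d(X)$ be its projective dimension as a bimodule. The normalized bar resolution shows that $d(X)$ is at most the height of $X$. If $X$ is a unique path space, so that $\Z X$ is a path ring, then $d(X)\le1$.

A $\Lambda X$-module that is free over $\Lambda$ has projective dimension at most $d(X)$. Hence every $\Lambda X$-module has projective dimension at most $d(X)+1$. The projective modules are the direct sums of representable ones.

\begin{definition}
An \emph{$X$-complex} over $\Lambda$ is a direct sum $C=\bigoplus_{x\in X}C_x$ of countable, free, $\Z/2$-graded $\Lambda$-modules with an odd endomorphism $\partial$ such that
\[ \partial^2=0\qquad\text{and}\qquad \partial(C_y)\subseteq\bigoplus_{x\le y}C_x . \]
Chain maps and chain homotopies are required to be triangular in the same sense. For locally closed $Y$, the compression of $\partial$ makes $C(Y)=\bigoplus_{x\in Y}C_x$ a complex. We let $\HH_X(C)$ be the collection of the groups $\HH_*(C(Y))$ with their six-term sequences.
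\end{definition}

For example, the matrix $1-A^t$ of a Cuntz-Krieger algebra with primitive ideal space $X$ defines an $X$-complex over $\Z$ whose differential vanishes on the even part.

\subsection{Diagrams of module spectra}
Let $R$ be either $\KU[1/N]$ or the differential graded ring $\Lambda[\beta^{\pm1}]$ with $|\beta|=2$ and zero differential. Both are commutative ring spectra with $\pi_*R=\Lambda[\beta^{\pm1}]$. Let $\Der(X;R)$ be the homotopy category of those functors $M$ from $(X,\le)$ to the $\infty$-category of $R$-modules that have countable homotopy groups. Then $\pi_*M$ is a $\Z/2$-graded $\Lambda X$-module.

Let $R_x$ be the diagram that is $R$ at the points $y\ge x$ and zero elsewhere. Sums of suspensions of the $R_x$ are called \emph{free}. For any diagram of spectra $M$ and open sets $V\subseteq U$, put
\[ M[U\setminus V]=\operatorname{cofibre}(\colim_VM\to\colim_UM). \]
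For $M\in\Der(X;R)$ let $\HH_X(M)$ consist of the groups $\pi_*M[Y]$ and their long exact sequences, made periodic by $\beta$.

The first part of the next proposition is essentially due to R.~Bentmann, \cite{Ben14}.

\begin{proposition}\label{prop:models}
\begin{enumerate}
\item $\Boot(X;\Lambda)$ is equivalent to $\Der(X;\KU[1/N])$ as a triangulated category, and $\K_X$ corresponds to $\HH_X$.
\item The homotopy category of $X$-complexes over $\Lambda$ is equivalent to the category $\Der(X;\Lambda[\beta^{\pm1}])$, compatibly with $\HH_X$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) $\K$-theory lifts to a stable, homotopy invariant functor $\mathbf K$ into $\KU$-modules that preserves countable sums and takes extensions to fibre sequences, cf.\ \cite{BEL21}. By the universal property of $\KK(X)$, the assignment $\A\mapsto M=(\mathbf K(\A(U_x)))_x$ is an exact functor on $\Boot(X)$. It sends $\C_x$ to $\KU_x$ and is bijective on morphisms out of $\C_x$, so it is fully faithful. Every diagram with countable homotopy has a finite resolution by countable free diagrams, so it lies in the image. The Mayer--Vietoris property gives $M[Y]\simeq\mathbf K(\A(Y))$. Now restrict to objects on which $N$ is invertible.

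(2) The target is the derived category of $\Z/2$-graded complexes of $\Lambda X$-modules with countable homology. An $X$-complex gives such a complex, $x\mapsto C(U_x)$. It is semifree: filter by a maximal chain of open sets, and filter each diagonal block by its cycles. Conversely, a countable semifree resolution is an $X$-complex.
\end{proof}

\subsection{Presentations}\label{subsec:pres}
A \emph{presentation} of a $C^*$-algebra consists of a sequence of generators and a program that lists all pairs $(w,r)$ with $\|w\|<r$. Here $r\in\Q$, and $w$ is a \emph{rational element}, that is, a $*$-polynomial in the generators over $\Q(i)$. An element is \emph{computable} if a program approximates it by rational elements to any given precision. A $*$-homomorphism is computable if the images of the generators form a computable sequence. A presentation \emph{over $X$} includes, for each open $U$, a computable sequence generating the ideal $\A(U)$.

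We name classes in $\K_1(\A)$ by computable unitaries in $1+M_n(\A)$, and we use $\K_0(\A)=\K_1(S\A)$, where $S$ is suspension. A group is \emph{solved} if we are given finitely many named generators and a complete finite set of relations among them.

\begin{definition}
An \emph{effective} algebra over $X$ is a nuclear algebra $\A\in\Boot(X)$, presented over $X$, for which the groups $\K_0(\A(x))$ and $\K_1(\A(x))$, $x\in X$, are solved.
\end{definition}

\section{Overview of results}\label{sec:overview}

Restorff classified the purely infinite Cuntz-Krieger algebras, \cite{Res06}, by means of the theory of block triangular matrices of M.~Boyle and D.~Huang, \cite{BH03}. This line of work was completed for unital graph algebras in \cite{ERRS21}.

For general Kirchberg $X$-algebras in $\Boot(X)$, the invariant $\K_X$ is complete exactly over disjoint unions of accordion spaces, \cite{MN12,BK11}. Algebras of real rank zero with at most four primitive ideals were treated in \cite{ARR12,ARR16}. Bentmann and Meyer then used an obstruction class to classify all Kirchberg $X$-algebras in $\Boot(X)$ over unique path spaces, \cite{BM17}. Their method needs projective resolutions of length two. For arbitrary $X$, an algebraic model was available after inverting all primes, cf.\ \cite{Ben13}.

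Our first theorem applies to every $X$ and makes no assumption on real rank or finite generation.

\begin{theorem}\label{thm:matrices}
Assume that every prime $p\le d(X)/2+1$ divides $N$. To each Kirchberg $X$-algebra $\A$ in $\Boot(X;\Lambda)$ one can assign an $X$-complex $C(\A)$ over $\Lambda$ and an isomorphism $\K_X(\A)\cong\HH_X(C(\A))$ such that the following hold.
\begin{enumerate}
\item $\A$ and $\B$ are $X$-equivariantly stably isomorphic if and only if $C(\A)$ and $C(\B)$ are homotopy equivalent. Every $X$-complex over $\Lambda$ is homotopy equivalent to some $C(\A)$.
\item If $\A$ and $\B$ are stable, an isomorphism $\K_X(\A)\to\K_X(\B)$ lifts to an $X$-equivariant isomorphism if and only if it is induced by a chain map $C(\A)\to C(\B)$.
\item If $\A$ and $\B$ are unital, the same is true for isomorphisms that preserve the class of the unit.
\end{enumerate}
\end{theorem}

Thus the lifting problem becomes a system of linear equations. Over unique path spaces, among them the pseudo-circle of \cite{ARR16}, one may take $N=1$. The value $N=2$ serves all spaces of height at most $3$, and $N=6$ serves all spaces of height at most $7$. None of the primes can be spared.

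\begin{theorem}[Proposition~\ref{prop:counter}]\label{thm:counter}
For every prime $p$ there are a space $X$ of height $2p-2$ and a Kirchberg $X$-algebra $\A$ in $\Boot(X)$, with finitely generated $\K$-theory, such that for no $N$ prime to $p$ is $\K_X(\A\otimes M_{N^\infty})$ isomorphic to $\HH_X(C)$ for an $X$-complex $C$ over $\Z[1/N]$.
\end{theorem}

\begin{corollary}
The conclusion of Theorem~\ref{thm:matrices} holds for all finite $T_0$-spaces of height at most $h$ if and only if $N$ is divisible by every prime $p\le h/2+1$.
\end{corollary}

One might hope that some other category of chain complexes models $\Boot(X)$ at all primes. Bentmann showed that the $n$-order, the usual test for this, gives no obstruction, \cite{Ben14}. Recall that a triangulated category is \emph{algebraic} if it is the homotopy category of a pretriangulated differential graded category.

\begin{theorem}[Proposition~\ref{prop:nonalg}]\label{thm:nonalg}
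For every prime $p$ there is a space $X$ of height $2p$ such that $\Boot(X;\Z[1/N])$ is not algebraic for any $N$ prime to $p$. In particular, $\Boot(X)$ fails to be algebraic for some $X$ of height four.
\end{theorem}

Theorem~\ref{thm:matrices} is an algebraicity theorem in the tradition of A.K.~Bousfield and J.~Franke, \cite{Bou85,Fra96}. Single $\KU$-modules at an odd prime were treated by I.~Patchkoria, \cite{Pat17}. The idea of comparing two categories through a common truncation is taken from P.~Pstr\k{a}gowski, \cite{Pst21}, and from \cite{PP21}. There the length of the truncation is governed by the sparseness of the homotopy groups, which for $\KU$ does not grow with $p$. We compare through a spherical Laurent ring instead, and we keep track of the $\K$-theory of all subquotients. It is this last requirement that makes the threshold exact.

At the small primes there is still a complete answer, of a different kind. For Cuntz-Krieger algebras and unital graph algebras, isomorphism is decidable by \cite{ERRS21} and the work of Boyle and B.~Steinberg, \cite{BS20}, which rests on the algorithms of F.~Grunewald and D.~Segal, \cite{GS80}. Those proofs start from the matrix of the graph. Theorem~\ref{thm:counter} shows that no such matrix exists in general, but decidability survives.

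\begin{theorem}\label{thm:decide}
There is an algorithm with the following input: a finite $T_0$-space $X$, effective algebras $\A$ and $\B$ over $X$, and finitely many named classes $\xi_j\in\K_{i_j}(\A(Y_j))$ and $\eta_j\in\K_{i_j}(\B(Y_j))$. It computes the group $\KK(X;\A,\B)$, and it decides whether some $\KK(X)$-equivalence takes each $\xi_j$ to $\eta_j$.

Moreover, there is a computable list of effective algebras in which every isomorphism class of $\Boot(X)$ with finitely generated $\K$-theory occurs exactly once.
\end{theorem}

Together with Theorem~\ref{thm:kirchberg} this gives the following. For the first two statements one runs through the finitely many homeomorphisms between the primitive ideal spaces.

\begin{corollary}\label{cor:decide}
For effective Kirchberg $X$-algebras over arbitrary finite spaces, one can decide stable isomorphism. For unital ones with named unit classes, one can decide isomorphism. One can also decide whether a given isomorphism of ideal-related $\K$-theory lifts to the stabilizations.
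\end{corollary}

\begin{corollary}\label{cor:kgraph}
The $\K$-theory of the $C^*$-algebra of a finite $k$-graph without sources can be computed from the $k$-graph, for every $k$. Among such algebras with finitely many ideals, isomorphism and stable isomorphism can be decided from the $k$-graphs.
\end{corollary}

The algorithm uses unbounded searches, and we obtain no estimate of its running time.

\section{Counterexamples at small primes}\label{sec:counter}

Fix a prime $p$. In this section, cohomology and topological $\K$-theory have compact supports and are localized at $p$.

Let $P=\C P^{p+1}\times\C P^{p+1}$, and let $a,b\in\HH^2(P)$ and $t\in\HH^2(\C P^p)$ be the usual generators. For $i=0,\dots,p+1$, choose a map $\C P^p\to P$ that pulls $a$ back to $t$ and $b$ back to $it$. By general position we may take these maps to be smooth embeddings with disjoint images $Y_i$. Choose a smooth triangulation of $P$ in which the $Y_i$ are subcomplexes, and let $L=P^{(2p)}$ be its $2p$-skeleton.

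We use two properties of $L$. First, $\HH^j(L)=\HH^j(P)$ for $j<2p$, so $L$ has no odd cohomology. Second, the open star $\st(\tau)$ in $L$ of any simplex has cohomology only in degree $2p$. Indeed, the open star in $P$ is a Euclidean space of dimension $4p+4$, and we have cut off its cochain complex above degree $2p$.

\begin{lemma}\label{lem:nosection}
There is no family of homomorphisms $s_Y\colon\HH^2(Y)\to\K^0(Y)$, natural for inclusions of subcomplexes $Y\subseteq L$, such that $s_L$ takes values of rank zero and $c_1\circ s_L$ is an automorphism of $\HH^2(L)$.
\end{lemma}

\begin{proof}
Suppose there is, and write $s=s_L$. The class $b-ia$ vanishes on $Y_i$, so $s(b-ia)$ does too. Thus each $b-ia$ is an eigenvector of $c_1\circ s$, which must be a scalar. After rescaling, it is the identity.

For each $(2p+1)$-simplex $\Delta$ of $P$ we have $\HH^2(\partial\Delta)=0$. So the values of $s$ vanish on $\partial\Delta$, and they extend to $P^{(2p+1)}$. They then extend to $P$, since $\HH^*(P,P^{(2p+1)})$ is concentrated in even degrees. Hence $\ch s(a)$ and $\ch s(b)$ lie in the $\Z_{(p)}$-algebra generated by $e^a-1$ and $e^b-1$ inside $\Q[a,b]/(a,b)^{p+1}$. A product of two or more of these generators has $p$-integral coefficients. The homogeneous parts of degree $p$ of $\ch s(a)$ and $\ch s(b)$ are therefore
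\[ F\equiv a^p/p!\quad\text{and}\quad G\equiv b^p/p!\pmod{\Z_{(p)}[a,b]} . \]
Restriction to $Y_i$ gives $G(1,i)=iF(1,i)$. So the form $aG-bF$, of degree $p+1$, vanishes on $p+2$ distinct lines and is zero. It follows that $(ab^p-a^pb)/p!$ is $p$-integral, which is false.
\end{proof}

Orient the simplices of $L$, and let $[\sigma:\tau]$ denote the incidence numbers. Let $(D,\delta)$ be the simplicial cochain complex over $\Z_{(p)}$, with the simplices as a basis. Let $D'\subseteq D$ be spanned by the simplices of dimension at least two.

Let $\mathcal E^j$ be the group of endomorphisms of $D$ of degree $j$ that send each simplex $\tau$ to a combination of simplices containing $\tau$. Define $\mathcal E'^j$ in the same way from $D'$. The graded commutator with $\delta$ makes $\mathcal E$ and $\mathcal E'$ complexes.

\begin{lemma}\label{lem:end}
\begin{enumerate}
\item $\HH^j(\mathcal E')=0$ for odd $j$.
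\item Let classes $c_e\in\HH^{2p}(\st e)$ be given for the edges $e$ of $L$, and assume that $\sum_e[e:v]c_e=0$ in $\HH^{2p}(\st v)$ for every vertex $v$. Then there is a cocycle $f\in\mathcal E'^{2p-2}$ such that $f(\delta e)$ represents $c_e$ for all $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluation at the sum of all vertices is a chain map $\mathcal E\to D$. Filter both sides by the dimension of the target simplex $\sigma$. On the graded piece belonging to $\sigma$, the map is the augmentation of the chain complex of the closed simplex $\sigma$. Hence $\HH^*(\mathcal E)\cong\HH^*(L)$, and this vanishes in odd degrees.

Restriction $\mathcal E\to\mathcal E'$ is surjective. Its kernel $\mathcal N$ has the subcomplex $\bigoplus_vC^*(\st v)$ with quotient $\bigoplus_eC^{*+1}(\st e)$. So $\HH^j(\mathcal N)=0$ for $j<2p-1$, and $\HH^{2p-1}(\mathcal N)$ is the group of families $(c_e)$ as in (2). Consider the exact sequence
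\[ \HH^j(\mathcal E)\to\HH^j(\mathcal E')\to\HH^{j+1}(\mathcal N)\to\HH^{j+1}(\mathcal E). \]
It gives (1) for $j\le2p-3$, and $\mathcal E'^j=0$ for $j>2p-2$. For $j=2p-2$ it shows that the middle map is onto. Up to sign, that map is $f\mapsto(f(\delta e))_e$.
\end{proof}

Let $X$ be the set of open simplices of $L$ of dimension at least two, with the quotient topology from $L\setminus L^{(1)}$. It has height $2p-2$. The algebra $\A=C_0(L\setminus L^{(1)})$ lies in $\Boot(X)$. By Theorem~\ref{thm:kirchberg} it is $\KK(X)$-equivalent to a Kirchberg $X$-algebra, so the next result proves Theorem~\ref{thm:counter}.

\begin{proposition}\label{prop:counter}
There is no $X$-complex $C$ over $\Z_{(p)}$ with $\K_X(\A)\otimes\Z_{(p)}\cong\HH_X(C)$.
\end{proposition}

\begin{proof}
Let $\phi$ be such an isomorphism. Choose generators $b_\sigma$ of the groups $\K^{\dim\sigma}(\sigma)$ of the open simplices of $L$ so that the boundary maps between adjacent simplices are the incidence numbers.

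We first reduce to the case $C=D'$. Each diagonal block $C_\sigma$ is the direct sum of its homology, which is free of rank one, and a contractible complex. The off-diagonal part of $\partial$ is triangular and nilpotent, so the homological perturbation lemma cancels the contractible summands. Identifying $\phi(b_\sigma)$ with $\sigma$, we may thus assume that $C=D'$ as a $\Z/2$-graded module and that
\[ \partial=\partial_1+\partial_3+\partial_5+\cdots,\qquad\partial_j\in\mathcal E'^j . \]
The boundary maps of two-point subsets show that $\partial_1=\delta$. The first nonzero $\partial_j$ with $j\ge3$ is a cocycle, because $\partial^2=0$. By Lemma~\ref{lem:end}(1) it equals $[\delta,g]$ with $g\in\mathcal E'^{j-1}$, and conjugation by $1+g$ removes it. Repeating this, we arrive at $\partial=\delta$, and still $\phi(b_\sigma)=\sigma$.

Next we normalize $\phi$ near the missing edges. For an edge $e$, let $\kappa_e\in\K^0(\st(e)\setminus e)$ be the boundary of $b_e$. The cohomology of $\st(e)\setminus e$ is $\Z_{(p)}\delta e\oplus\HH^{2p}(\st e)$. Restricting to the two-dimensional simplices, we find that
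\[ \phi(\kappa_e)=\delta e+c_e\qquad\text{with }c_e\in\HH^{2p}(\st e). \]
Let $v$ be a vertex. Two successive boundary maps compose to zero, so $\sum_e[e:v]\kappa_e=0$ in $\K^0(\st(v)\setminus L^{(1)})$. Also $\sum_e[e:v]\delta e=0$. Hence $\sum_e[e:v]c_e=0$ in $\HH^{2p}(\st(v)\setminus L^{(1)})=\HH^{2p}(\st v)$. Take $f$ from Lemma~\ref{lem:end}(2), and compose $\phi$ with the automorphism induced by the chain map $1-f$. Since $f(c_e)=0$ for degree reasons, we now have $\phi(\kappa_e)=\delta e$ for all $e$.

For a subcomplex $Y\subseteq L$, the group $\HH^2(Y\setminus L^{(1)})$ is the group $Z^2(Y)$ of $2$-cocycles on $Y$. Consider the natural maps
\[ Z^2(Y)\xrightarrow{\ \phi^{-1}\ }\K^0(Y\setminus L^{(1)})\longrightarrow\K^0(Y). \]
They kill coboundaries, since every $\kappa_e$ vanishes in $\K^0(L)$. So they induce natural maps $s_Y\colon\HH^2(Y)\to\K^0(Y)$ with values of rank zero. Restriction to the two-dimensional simplices shows that $c_1\circ s_L=\pm\mathrm{id}$. This contradicts Lemma~\ref{lem:nosection}.
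\end{proof}

\begin{proposition}\label{prop:nonalg}
Let $X$ be the set of all simplices of $L$, with the subcomplexes as open sets. If $p\nmid N$, then $\Boot(X;\Lambda)$ is not algebraic.
\end{proposition}

\begin{proof}
Identify the category with $\Der=\Der(X;R)$ for $R=\KU[1/N]$. For open $U$, let $\Der_U$ be the localizing subcategory generated by the $R_x$ with $x\in U$. Its inclusion has a right adjoint $M\mapsto M_U$, given by restriction to $U$ followed by left Kan extension. Let $M$ be the constant diagram $R$. Then $\Der(\Sigma^jM_U,M)$ is the cohomology $R^{-j}$ of the subcomplex $U$, naturally in $U$.

Suppose that $\Der$ is algebraic, hence the homotopy category of a $\Z$-linear stable $\infty$-category. The right adjoints exist in that $\infty$-category as well, and they make $M_U$ a functor of $U$ there. Let $Q$ be the pushout of $M_U\leftarrow M_{U\cap V}\to M_V$. It lies in $\Der_{U\cup V}$. The cofibre $M_V/M_{U\cap V}$ of $M_U\to Q$ is right orthogonal to $\Der_U$, and likewise with $U$ and $V$ interchanged. So $Q\to M$ is bijective on maps out of $\Der_U$ and $\Der_V$, which gives $Q\simeq M_{U\cup V}$.

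Therefore $U\mapsto\map(M_U,M)$ is a sheaf on $X$ with values in the derived $\infty$-category of $\Z$. Its value on a closed simplex has homology $\Lambda[\beta^{\pm1}]$, with the restrictions of the global classes $\beta^n$ as a basis. So it is the constant sheaf $\bigoplus_n\Lambda[2n]$. This gives isomorphisms $\HH^{\mathrm{even}}(Y)\cong\K^0(Y)$ that are natural in the subcomplex $Y$. By naturality they preserve the skeletal filtration, so their restrictions to $\HH^2(Y)$ contradict Lemma~\ref{lem:nosection}.
\end{proof}

\section{Preliminary homological algebra}\label{sec:hom}

In this section and the next, $p$ is the least prime not dividing $N$, and $m=2p-2$. As before, $R$ is $\KU[1/N]$ or $\Lambda[\beta^{\pm1}]$.

A \emph{filtered spectrum} is a sequence $\cdots\to F^{n+1}\to F^n\to\cdots$ of spectra. Filtered spectra form a symmetric monoidal stable $\infty$-category under Day convolution. Let $S^j(k)$ be the invertible object that is $S^j$ in the levels $n\le k$ and zero above.

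Let $c\colon\Z\to\Z$ be nondecreasing and subadditive with $c(0)=0$. Call $F$ \emph{$c$-connective} if each $F^n$ is $c(n)$-connective. This defines a $t$-structure whose truncations are computed levelwise. Its connective part is generated by the $S^{c(n)}(n)$, so it contains the unit and is closed under products. Hence truncations of $c$-connective algebras are again algebras, \cite[\S2.2.1]{Lur17}. Unless we say otherwise, $c(n)=n$.

The Whitehead tower $\W M=(\tau_{\ge n}M)_n$ is the connective cover of the constant filtered spectrum $M$. So $\W R$ is a commutative algebra, and $\W$ takes $R$-modules to $\W R$-modules. This functor is fully faithful on mapping spaces: a map from $\W M$ to $\W M'$ is the same as a map to the constant object $M'$, and hence the same as an $R$-module map from $\colim\W M=M$ to $M'$.

\begin{lemma}\label{lem:trunc}
There is an associative algebra $T$ in filtered spectra that receives, for both choices of $R$, an algebra map $\W R\to T$ identifying $T^n$ with $\tau_{[n,n+m-1]}R$. The two images of $\beta$ in $\pi_2T^2$ agree.
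\end{lemma}

\begin{proof}
Since $\Z$ is the loop space of the circle, the invertible object $S^2(2)$ extends to a monoidal functor from $\Z$ to invertible filtered spectra. Its colimit is an associative algebra $\bigoplus_{k\in\Z}S^{2k}(2k)$, a filtered form of the spherical Laurent ring of \cite{Lur15}. Let $E$ be this algebra with $N$ inverted.

After base change to $\W R$, the element $\beta$ trivializes $S^2(2)$ and hence the monoidal functor. So $\W R\otimes E$ is the group algebra of $\Z$ over $\W R$. The augmentation gives an algebra map $E\to\W R$ that sends the generator to $\beta$.

Put $c(n)=2\lceil n/2\rceil$. Both $E$ and $\W R$ are $c$-connective. We have $E^n=\bigoplus_{2k\ge c(n)}S^{2k}[1/N]$, and by Serre's theorem $\pi_jS^0[1/N]=0$ for $0<j\le2p-4=m-2$. Therefore $E^n\to\tau_{\ge n}R$ is bijective on $\pi_j$ for $j\le c(n)+m-2$. Let $T$ be the $(m-2)$-truncation of $E$ for the $t$-structure given by $c$. It is then also the corresponding truncation of $\W R$. Finally, $c(n)+m-2$ equals $n+m-1$ for odd $n$. For even $n$ it equals $n+m-2$, and $\pi_{n+m-1}R=0$.
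\end{proof}

Let $\mathcal Q$ be the homotopy category of functors from $X$ to left $T$-modules. Define
\[ \Phi_R\colon\Der(X;R)\to\mathcal Q,\qquad\Phi_RM=T\otimes_{\W R}\W M . \]
As a right $\W R$-module, $T$ is the $(m-1)$-truncation of $\W R$. So it is the cofibre of the structure map $S^0(-m)\otimes\W R\to\W R$. It follows that
\begin{equation}\label{eq:Phi}
(\Phi_RM)^n=\tau_{[n,n+m-1]}M,\qquad\text{that is,}\qquad\Phi_RM=\tau_{\le m-1}\W M .
\end{equation}
In particular $\Phi_RM$ determines $\pi_*M$, and $\Phi_R$ reflects isomorphisms.

\begin{lemma}\label{lem:full}
If $d(X)<m$, then $\Phi_R$ is full.
\end{lemma}

\begin{proof}
By adjunction and \eqref{eq:Phi}, we must show that
\[ \map(\W M,\W M')\to\map(\W M,\tau_{\le m-1}\W M') \]
is onto on $\pi_0$. These are mapping spectra of diagrams of $\W R$-modules. The fibre is the limit of a tower with layers $\Sigma^k\map(\W M,H_k)$ for $k\ge m$, where $H_k$ is the $k$th homotopy object of $\W M'$.

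The object $H_k$ is a diagram of modules over $T_0=\tau_{\le0}\W R$. Such diagrams form the derived category of $\Z/2$-graded $\Lambda X$-modules, because the free ones are compact projective generators lying in the heart. As in \eqref{eq:Phi}, $T_0\otimes_{\W R}\W M$ is the object $\pi_*M$ of the heart. Hence
\[ \pi_{-s}\map(\W M,H_k)=\operatorname{Ext}^s_{\Lambda X}(\pi_*M,\pi_{*+k}M'), \]
and this vanishes for $s>d(X)+1$. Since $d(X)+1\le m$, the $k$th layer is $(k-m)$-connective. The homotopy groups of the tower therefore stabilize, and its limit is connective. So the map is onto on $\pi_0$.
\end{proof}

\section{Algebras with the small primes inverted}\label{sec:matrices}

We assume the hypothesis of Theorem~\ref{thm:matrices}. It says that $p>d(X)/2+1$, that is, $d=d(X)\le m-1$.

\begin{lemma}\label{lem:image}
The two functors $\Phi_R$ have the same essential image.
\end{lemma}

\begin{proof}
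Let $R$ and $R'$ be the two ring spectra in either order, and let $M'\in\Der(X;R')$. We find $M$ with $\Phi_RM\cong\Phi_{R'}M'$ by induction on the projective dimension of $\pi_*M'$.

If $\pi_*M'$ is projective, then $M'$ is free. Both functors preserve sums, and they send $\Sigma^jR_x$ and $\Sigma^jR'_x$ to the same object, namely $T\otimes S^j(j)$ placed at the points $y\ge x$. So the corresponding free $M$ will do.

Otherwise choose a triangle $M_1'\to M_0'\to M'$ that is short exact on $\pi_*$, with $M_0'$ free. By induction there are $M_1$ and $M_0$ with $\Phi_RM_i\cong\Phi_{R'}M_i'$. By Lemma~\ref{lem:full}, the map $\Phi_{R'}M_1'\to\Phi_{R'}M_0'$ comes from a map $M_1\to M_0$. That map is injective on $\pi_*$. Let $M$ be its cofibre. The functor $\W$ preserves cofibre sequences that are short exact on $\pi_*$. So $\Phi_RM$ and $\Phi_{R'}M'$ are cofibres of the same map.
\end{proof}

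\begin{lemma}\label{lem:FK}
There is a single functor $\mathcal H$ on this essential image such that $\mathcal H\circ\Phi_R\cong\HH_X$ for both $R$.
\end{lemma}

\begin{proof}
Let $Y$ be locally closed, and let $\Z_Y$ be the right $\Z X$-module that is $\Z$ on $Y$ and zero elsewhere. For a diagram $G$ of abelian groups, $\pi_sG[Y]=\operatorname{Tor}_s^{\Z X}(\Z_Y,G)$. This vanishes unless $0\le s\le d$. Consequently the functor $G\mapsto G[Y]$ on diagrams of spectra preserves connectivity, and it raises an upper bound on the degrees of the homotopy groups by at most $d$.

Put $j=n+m-1$ and consider
\[ M[Y]\longleftarrow(\tau_{\ge n}M)[Y]\longrightarrow(\Phi_RM)^n[Y]. \]
The cofibre of the left map has homotopy only in degrees at most $n-1+d\le j-1$. The fibre of the right map is $(j+1)$-connective. So both maps are bijective on $\pi_j$, and
\[ \pi_jM[Y]\cong\pi_j\bigl((\Phi_RM)^{j-m+1}[Y]\bigr) \]
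naturally in $M$ and $Y$.

Under this isomorphism, a boundary map of $\HH_X(M)$ becomes the boundary map of the diagram $(\Phi_RM)^n$ followed by the structure map to $(\Phi_RM)^{n-1}$. Periodicity becomes multiplication by $\beta\in\pi_2T^2$. These descriptions involve only the diagram of $T$-modules $\Phi_RM$, and they define $\mathcal H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrices}]
By Proposition~\ref{prop:models}, we have a functor $\Phi$ from $\Boot(X;\Lambda)$ to $\mathcal Q$ and a functor $\Phi'$ from the homotopy category of $X$-complexes to $\mathcal Q$. Both are full and reflect isomorphisms, and they have the same essential image. Choose $C(\A)$ together with an isomorphism $\Phi\A\cong\Phi'C(\A)$. This gives a bijection on isomorphism classes, and (1) follows from Theorem~\ref{thm:kirchberg}.

Lemma~\ref{lem:FK} supplies the isomorphism $\K_X(\A)\cong\HH_X(C(\A))$. By fullness, the following are equivalent for a map $\K_X(\A)\to\K_X(\B)$: it comes from $\KK(X;\A,\B)$; it comes from a morphism in $\mathcal Q$; it comes from a chain map. A $\KK(X)$-class that induces an isomorphism is invertible. So (2) and (3) follow from Theorem~\ref{thm:kirchberg}.
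\end{proof}

\section{Algebras with finitely generated $\K$-theory}\label{sec:decide}

We now prove Theorem~\ref{thm:decide}. Every construction below is uniform in its input.

Presentations pass to direct sums, to $C([0,1],\A)$, to subalgebras and ideals generated by computable sequences, and to quotients by such ideals. They also pass to unitizations and matrix algebras. There one certifies $\|w\|<r$ by finding $\varepsilon>0$ and a sum of hermitian squares of rational elements whose distance from $r^2-\varepsilon-w^*w$, estimated entry by entry, is less than $\varepsilon$. The same search, carried out modulo the relations, gives a presentation of the universal $C^*$-algebra on finitely many partial isometries subject to finitely many rational polynomial relations, cf.\ \cite{FNT14}.

For computable equivariant $*$-homomorphisms $\phi\colon\A\to\E$ and $\psi\colon\B\to\E$, the \emph{homotopy pullback}
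\[ \{(a,b,g)\in\A\oplus\B\oplus C([0,1],\E)\mid g(0)=\phi(a),\ g(1)=\psi(b)\} \]
is presented over $X$. Indeed, it and its distinguished ideals are generated by elements of the forms $(a,0,(1-t)\phi(a))$, $(0,b,t\psi(b))$ and $(0,0,t^k(1-t)e)$ with $k\ge1$. Suspensions and mapping cones are special cases.

\begin{definition}
An abelian group whose elements are denoted by finite names is \emph{enumerated} if a computable sequence of names exhausts it, addition can be computed on names, and some procedure halts on a name exactly when it denotes zero. A homomorphism is \emph{computable} if it can be computed on names.
\end{definition}

In an enumerated group, negatives can be found by search. So can preimages under computable homomorphisms, when they exist. Hence computable isomorphisms have computable inverses, and in a solved enumerated group every name can be expressed in the generators.

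\begin{lemma}\label{lem:five}
Let $G_1\to G_2\to G_3\to G_4\to G_5$ be an exact sequence of computable homomorphisms of enumerated groups. If the four outer groups are solved, then $G_3$ can be solved.
\end{lemma}

\begin{proof}
Linear algebra gives finite presentations of the cokernel of $G_1\to G_2$ and the kernel of $G_4\to G_5$. Search for lifts to $G_3$ of the generators of the kernel. For each relation among these generators, search for an element of $G_2$ that maps to the same combination of the lifts. These data present $G_3$.
\end{proof}

The group $\K_1(\A)$ of a presented algebra is enumerated, cf.\ \cite{EGMM25}. It is exhausted by the polar parts of rational matrices that are certified to be almost unitary. A class is zero exactly when a finite chain of such matrices, each close to the next, joins a stabilization of it to $1$.

Computable $*$-homomorphisms induce computable maps. The Bott map is computable, being given by a formula. The boundary maps of an extension are computable too, since they are obtained by inverting the isomorphism induced by the inclusion of the ideal into the mapping cone of the quotient map. Lemma~\ref{lem:five} therefore has the following consequences.
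\begin{itemize}
\item If $\A$ is effective, all the groups $\K_1(S^k\A(Y))$ can be solved.
\item Sums, matrix algebras and homotopy pullbacks of effective algebras are effective.
\item One can decide whether a computable equivariant $*$-homomorphism of effective algebras is a $\K$-equivalence.
\end{itemize}

We call the algebras $M_n(S^k\A)$ the \emph{amplifications} of $\A$ of degree $k$. A unitary from our list for $\K_1(S^k\A(U_x))$ defines a computable equivariant $*$-homomorphism $\phi\colon S\C_x\to M_n(S^k\A)$. Its mapping cone contains an amplification of $\A$ as an ideal. Up to suspension, this inclusion is the map in $\Boot(X)$ that kills the given $\K$-theory class by attaching one cell.

An \emph{expansion} of $\A$ is an algebra $\E$ obtained by finitely many such steps, together with the resulting inclusion $\iota$ of an amplification of $\A$. If $\A$ is effective, its expansions are effective, and they can be listed.

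\begin{lemma}\label{lem:expand}
Let $\A$ be effective, and let $\alpha\colon\A\to\B$ be a morphism in $\Boot(X)$, where $\B$ has finitely generated $\K$-theory. Then there are an expansion $\iota\colon M_n(S^k\A)\to\E$ and an isomorphism $\E\cong S^k\B$ in $\Boot(X)$ that takes $\iota$ to $S^k\alpha$.
\end{lemma}

\begin{proof}
Let $F\to\A$ be the fibre of $\alpha$. The $\Z X$-module $(\K_*(F(U_x)))_x$ is finitely generated and has finite projective dimension. Choose a finite sum $Q$ of suspensions of objects $\C_x$ and a morphism $Q\to F$ that is onto on this module, and bijective if the module is projective.

Attach the summands of $Q$ to $\A$ one after another. This gives an expansion that is, up to suspension, the cofibre of $Q\to\A$. By the octahedral axiom, $\alpha$ extends to it, and the fibre of the extension is the cofibre of $Q\to F$. The new fibre is zero, or its module has smaller projective dimension. The claim follows by induction.
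\end{proof}

\begin{proposition}\label{prop:enum}
For effective $\A$ and $\B$, the group $\KK(X;\A,\B)$ is enumerated. The Kasparov product, the class of a computable equivariant $*$-homomorphism, and the action on $\K_X$ are computable.
\end{proposition}

\begin{proof}
A name is a pair $\A'\xleftarrow{\,w\,}\mathfrak P\xrightarrow{\,g\,}\B'$ of computable equivariant $*$-homomorphisms. Here $\A'$ and $\B'$ are amplifications of $\A$ and $\B$ of the same degree $k$, the algebra $\mathfrak P$ is effective, and $w$ is a $\K$-equivalence. The name denotes the class $\alpha$ with $S^k\alpha=gw^{-1}$. The last two assertions are then clear.

To compose two names, amplify them until the middle algebras agree, and take the homotopy pullback. To add two names, amplify them until the algebras $\A'$ agree, take the homotopy pullback of the maps $w$, and form the block sum of the maps $g$.

Next, list the expansions $\A'\oplus\B'\to\E$ of $\A\oplus\B$, and keep those for which $\B'\to\E$ is a $\K$-equivalence. The homotopy pullback of $\A'\to\E\leftarrow\B'$ is then a name. Every class $\alpha$ receives such a name, by Lemma~\ref{lem:expand} applied to $(\alpha,\mathrm{id})\colon\A\oplus\B\to\B$.

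Finally, a name denotes zero exactly when $g$ vanishes in $\Boot(X)$. This happens exactly when the inclusion $S\B'\to\Cone(g)$ has a left inverse in $\Boot(X)$. By Lemma~\ref{lem:expand}, it is equivalent to ask for an expansion $\E$ of $\Cone(g)$ such that the induced map from an amplification of $S\B'$ to $\E$ is a $\K$-equivalence. We search for one.
\end{proof}

\begin{proposition}\label{prop:solve}
For effective $\A$ and $\B$, the group $\KK(X;\A,\B)$ can be solved.
\end{proposition}

\begin{proof}
Fix $\B$, and call $\A$ \emph{good} if we can solve $\KK(X;S^j\A,\B)$ for all $j\ge0$. The algebra $S\C_x$ is good, because evaluation at the generator is a computable isomorphism onto a $\K$-group of $\B(U_x)$.

By Lemma~\ref{lem:expand} applied to $\A\to0$, some expansion of $\A$ has trivial $\K_X$. We find one by search. Let $\A=\A_0,\A_1,\dots,\A_r$ be its stages. The last stage is zero in $\Boot(X)$, so it is good.

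Suppose that $\A_{i+1}=\Cone(S\C_x\to\A_i')$ is good, where $\A_i'$ is an amplification of $\A_i$. Apply $\KK(X;S^j(-),\B)$ to the Puppe sequence
\[ S\A_{i+1}\to S^2\C_x\to S\A_i'\to\A_{i+1}\to S\C_x . \]
By Proposition~\ref{prop:enum} and Lemma~\ref{lem:five}, the algebra $S\A_i'$ is good. Each $S^j\A_i$ is $\KK(X)$-equivalent to $S\A_i'$ or to $S^2\A_i'$. We find a named equivalence by search, and composition with it transports the solution. So $\A_i$ is good, and the claim follows by downward induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decide}]
We use the following consequence of \cite{GS80}, proved in \cite{BS20}: one can decide whether two representations of a finite quiver by finitely presented abelian groups are isomorphic.

Put $\mathfrak G=\A\oplus\B$. Fix finite sets of additive generators of the ring $\KK(X;\mathfrak G,\mathfrak G)$ and of the groups $\K_i(\mathfrak G(Y))$. Associate to $\A$ the representation with vertices $\KK(X;\mathfrak G,\A)$, the groups $\K_i(\A(Y))$, and one copy of $\Z$, and with the following arrows:
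\begin{itemize}
\item the loops $f\mapsto f\circ\gamma$ at $\KK(X;\mathfrak G,\A)$, for the chosen generators $\gamma$;
\item the maps $\KK(X;\mathfrak G,\A)\to\K_i(\A(Y))$, $f\mapsto f_*\zeta$, for the chosen generators $\zeta$;
\item the maps $\Z\to\K_{i_j}(\A(Y_j))$ that send $1$ to $\xi_j$.
\end{itemize}
Do the same for $\B$ and the $\eta_j$. Both representations can be computed, by Propositions~\ref{prop:enum} and~\ref{prop:solve}.

An equivalence as in the theorem induces an isomorphism of the representations. Conversely, let such an isomorphism be given. Its first component is an isomorphism of right $\KK(X;\mathfrak G,\mathfrak G)$-modules. Since $\A$ and $\B$ are summands of $\mathfrak G$, Yoneda's lemma shows that it is composition with a $\KK(X)$-equivalence $\alpha$. The arrows of the second kind are jointly surjective, so the components at the $\K$-groups are given by $\alpha_*$. The component at $\Z$ is a sign. Hence $\alpha$ or $-\alpha$ takes each $\xi_j$ to $\eta_j$.

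For the last assertion, apply Lemma~\ref{lem:expand} to $0\to\B$. It shows that the expansions of the zero algebra and their suspensions represent all objects with finitely generated $\K$-theory. List them, and discard each one that is equivalent to an earlier one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kgraph}]
Let $\Gamma$ be a finite $k$-graph without sources. The algebra $C^*(\Gamma)$ is nuclear and satisfies the UCT, \cite{KP00}. It is universal for finitely many relations on the vertex projections $p_v$ and the partial isometries $s_e$ of the edges, so it is presented. We solve its $\K$-groups by induction on $k$. For $k=0$ it is $\C^{\Gamma^0}$.

Let $\Gamma'$ be obtained by deleting the edges of colour $k$. By gauge-invariant uniqueness, $\B=C^*(\Gamma')$ is a unital subalgebra of $C^*(\Gamma)$. Let $e$ and $f$ range over the deleted edges. We have $\sum_es_es_e^*=1$. If $b$ is a generator of $\B$ or the adjoint of one, the factorization rules express $s_f^*bs_e$ as a polynomial in the generators of $\B$. So $\sum_es_e\B$ is a finitely generated projective correspondence over $\B$ with injective unital left action. By the gauge-invariant uniqueness theorem of \cite{Kat04}, its Cuntz--Pimsner algebra is $C^*(\Gamma)$.

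Its Toeplitz algebra $\mathfrak T$ is generated by a unital copy of $\B$ and elements $t_e$, subject to the finitely many relations
\[ t_f^*t_e=s_f^*s_e,\qquad bt_e=\sum_ft_f\,(s_f^*bs_e). \]
So $\mathfrak T$ is presented. The kernel $\mathfrak J$ of $\mathfrak T\to C^*(\Gamma)$ is generated by $q=1-\sum_et_et_e^*$, and $b\mapsto bq$ identifies $\B$ with the full corner $q\mathfrak Jq$. The inclusion $\B\to\mathfrak T$ is bijective on $\K$-theory, \cite{Pim97,Kat04}. Both maps are computable, so the $\K$-groups of $\mathfrak J$ and $\mathfrak T$ are solved. Lemma~\ref{lem:five} now solves those of $C^*(\Gamma)$.

Assume that $C^*(\Gamma)$ has finitely many ideals. The divisible group $\mathbb T^k$ acts trivially on any finite set, so all ideals are gauge-invariant. By \cite[Theorem~5.2]{RSY03}, they correspond to the saturated hereditary sets of vertices. Thus we can compute the primitive ideal space $X$ and a presentation over it. By the same theorem, each simple subquotient has as a full corner the algebra of an explicit finite subgraph without sources. So $C^*(\Gamma)$ is effective.

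These subgraphs contain cycles, so their simple algebras are purely infinite, \cite[\S5]{ES12}. Absorption of $\mathcal O_\infty$ passes to extensions, \cite{TW07}. Hence $C^*(\Gamma)$ is a unital Kirchberg $X$-algebra with unit $\sum_vp_v$, and Corollary~\ref{cor:decide} applies.
\end{proof}

\end{document}
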